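\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{restated}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\Delta}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GI}{GI}

\title{A short proof of the inverse theorem for the $U^d$ norm\\ in degree $d+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

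\begin{document}
\maketitle

\begin{abstract}
Milo and Moshkovitz obtained a nearly polynomial bound in the inverse theorem for the Gowers $U^d$ norm, for polynomials of degree $d+1$ over finite fields of characteristic above $d+1$. We show that a stronger bound follows from two linear changes of variables: a polynomial of this degree whose phase has $U^d$ norm $\varepsilon$ has correlation at least $\varepsilon^{2^d}$ with a polynomial of degree below $d$. The proof takes under a page, uses no notion of rank, and quotes no theorem.

A similar substitution, combined with the Gowers--Cauchy--Schwarz inequality, gives a polynomial bound in every fixed degree below the characteristic. This includes the second theorem of Milo and Moshkovitz, on homogeneous polynomials of degree below $2d$.
\end{abstract}

\section{Introduction}

Fix a finite field $\F$ and a nontrivial additive character $\chi$ of $\F$, and put $V=\F^n$. For $f\colon V\to\F$ and $v\in V$, let $\D_vf(x)=f(x+v)-f(x)$. Iterating along $\bv=(v_1,\ldots,v_d)\in V^d$ gives the \emph{discrete derivative}
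\[\D^d_\bv f(x)=\D_{v_d}\cdots\D_{v_1}f(x),\]
which we denote by $\D^df$ when it is viewed as a function of $(x,\bv)\in V^{d+1}$. The \emph{bias} of an $\F$-valued function $F$ on a finite set, and the \emph{correlation} of $f$ with degree below $d$, are
\[\bias(F)=\Big|\Exp_y\chi(F(y))\Big|
\quad\text{and}\quad
\cor_{<d}(f)=\max_{\deg(P)<d}\bias(f-P).\]
Here $P$ ranges over polynomials, and all averages are uniform. The Gowers norm~\cite{Gow01} of the phase $\chi(f)$ is given by $\norm{\chi(f)}_{U^d}^{2^d}=\bias(\D^df)$.

Repeated use of Cauchy--Schwarz shows that $\cor_{<d}(f)\le\bias(\D^df)^{1/2^d}$. In high characteristic, the inverse theorem of Bergelson, Tao and Ziegler~\cite{BTZ10,TZ10} supplies a lower bound on $\cor_{<d}(f)$ in terms of $\bias(\D^df)$ that is independent of $n$. The \emph{Polynomial Gowers Inverse} conjecture asks for this lower bound to be a power of the bias. Over a fixed prime field, polynomial bounds are known for $d=3$~\cite{GGMT24,GGMT25} and $d=4$~\cite{GP26}, and Mili\'cevi\'c~\cite{Mil26} has proved a quasipolynomial bound for every $d$ in high characteristic.

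\subsection{Gowers inverse in low degree}

Following~\cite{MM26}, write $\GI_d(k)$ for the inverse theorem restricted to polynomials $f$ with $\deg(f)\le k<\ch(\F)$. Its qualitative form is due to Green and Tao~\cite{GT09}. Mili\'cevi\'c and Ran\dj elovi\'c~\cite{MR25} gave a polynomial bound for $\GI_d(d)$. Milo and Moshkovitz~\cite[Theorem~1]{MM26} then proved $\GI_d(d+1)$ in the form
\begin{equation}\label{eq:MM}
\cor_{<d}(f)\ge\exp\big(-O_d(\log(1/\delta)^{1+o(1)})\big),
\qquad\text{where }\delta=\bias(\D^df).
\end{equation}
Their proof applies the Moshkovitz--Zhu bound on partition rank in terms of analytic rank~\cite{MZ24} to two multilinear forms. It merges the two resulting decompositions by means of a new rank, $\rk^*$, and extracts a correlating polynomial through a perturbation lemma and a correlation lemma. Chen and Ye~\cite{CY26} have since shown that partition rank is linear in analytic rank. Using their theorem in place of~\cite{MZ24} improves~\eqref{eq:MM} to $\delta^{O_d(1)}$, with the rest of the argument unchanged.

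We give a direct proof that needs none of these ingredients and has exponent $1$.

\begin{main}\label{thm:main}
Let $d\ge1$ and $\ch(\F)>d+1$. Every polynomial $f\colon\F^n\to\F$ of degree at most $d+1$ satisfies
\[\cor_{<d}(f)\ge\bias(\D^df).\]
\end{main}

The reason is that the domain of $\D^df$ splits into parallel copies of $V$, on each of which $\D^df$ is equal to $f$ minus a polynomial of degree below $d$.

The bound~\eqref{eq:MM} is also proved in~\cite[Theorem~2]{MM26} for homogeneous $f$ with $\deg(f)<2d$ and $\deg(f)<\ch(\F)$. A second short argument makes that bound polynomial, and removes both the homogeneity and the restriction $\deg(f)<2d$.

\begin{main}\label{thm:all}
Let $1\le d\le k<\ch(\F)$. Every polynomial $f\colon\F^n\to\F$ of degree at most $k$ satisfies
\[\cor_{<d}(f)\ge\bias(\D^df)^{C},
\qquad\text{where } C=\prod_{m=d}^k(2^m+1).\]
\end{main}

Thus $\GI_d(k)$ holds with a polynomial bound for all $d$ and $k$, with an exponent that does not depend on the field. We are not aware of an earlier polynomial bound in this generality.

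The two proofs are independent. The whole proof of Theorem~\ref{thm:main} consists of Sections~\ref{sec:prelim} and~\ref{sec:main}.

\section{Preliminaries and proof outline}

\subsection{Preliminaries}\label{sec:prelim}

If $m<\ch(\F)$, every homogeneous polynomial of degree $m$ can be written as $M(x,\ldots,x)$ for a symmetric $m$-linear form $M\colon V^m\to\F$. Indeed, for a product $\ell_1\cdots\ell_m$ of coordinate functions, take $M(u_1,\ldots,u_m)=\frac1{m!}\sum_{\sigma}\prod_j\ell_j(u_{\sigma(j)})$, where $\sigma$ runs over the permutations of $[m]=\{1,\ldots,m\}$.

For $S\subseteq[d]$ put $v_S=\sum_{i\in S}v_i$. Unwinding the definition of the derivative gives
\begin{equation}\label{eq:cube}
\D^d_\bv f(x)=\sum_{S\subseteq[d]}(-1)^{d-|S|}f(x+v_S).
\end{equation}
This has the following standard consequence (compare~\cite[Section~5]{MM26}).

\begin{fact}\label{fact:words}
Let $g(x)=M(x,\ldots,x)$ with $M$ an $m$-linear form. Then $\D^d_\bv g(x)$ is the sum of $M(w)$ over the words $w$ of length $m$ in the letters $x,v_1,\ldots,v_d$ that use every $v_i$.
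\end{fact}
\begin{proof}
Apply~\eqref{eq:cube} to $g$ and expand each $g(x+v_S)$ by multilinearity. A word that uses exactly the $v_i$ with $i\in I$ has total coefficient $\sum_{I\subseteq S\subseteq[d]}(-1)^{d-|S|}$. This is $1$ if $I=[d]$, and $0$ otherwise.
\end{proof}

\subsection{Proof outline}

The usual route back from a multilinear form to a polynomial is restriction to the diagonal $(x,\ldots,x)$. The diagonal is a tiny part of the domain, so bias does not obviously pass to it. This is why one normally converts bias into low rank first, since low rank does survive restriction.

We use instead all the translates $(x+a_1,\ldots,x+a_m)$ of the diagonal. They partition the domain, so one of them carries at least as much bias as the whole. Translating the diagonal does not change the top-degree component of the restricted polynomial, and this already settles $\GI_d(d)$.

In degree $d+1$ we must also preserve the second-highest component. For a symmetric form, the change in that component is linear in $\sum_ia_i$, and each translate can be parametrized so that $\sum_ia_i=0$. The model is the substitution that removes the quadratic term of a cubic:
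\[(x+a_1)(x+a_2)(x+a_3)=x^3+(\text{terms of degree at most }1)
\quad\text{if } a_1+a_2+a_3=0.\]

For Theorem~\ref{thm:all}, the translates of the diagonal are used to expand a phase of large Gowers norm into phases of lower degree. We apply this expansion to all but one of the $2^d$ terms in~\eqref{eq:cube}. The Gowers--Cauchy--Schwarz inequality shows that the new phases we select again have large Gowers norm, so the step can be repeated.

\section{Averaging lemma, the general and the degree-$d$ cases}\label{sec:all}

This section proves Theorem~\ref{thm:all}. The lemma below is the observation of Bogdanov and Viola~\cite{BV10}, that a biased function can be recovered from its random derivatives, applied to a multilinear form and evaluated on the diagonal. An $L^2$-approximate version, with the same bound on the sum of the coefficients, is used in~\cite[proof of Corollary~27]{MR25}.

\begin{lemma}[averaging lemma]\label{lem:avg}
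Let $P$ be a polynomial of degree at most $m$, where $1\le m<\ch(\F)$. There are polynomials $Q_\ba$, for $\ba\in V^m$, of degree below $m$ such that
\[\bias(\D^mP)\cdot\chi(P(x))=\Exp_{\ba\in V^m}\chi(Q_\ba(x))
\qquad\text{for every }x\in V.\]
\end{lemma}
\begin{proof}
Write the degree-$m$ component of $P$ as $M(x,\ldots,x)$ with $M$ symmetric and $m$-linear. Then
\[Q_\ba(x)=P(x)-M(x+a_1,\ldots,x+a_m)\]
has degree below $m$. For fixed $x$ the tuple $(x+a_1,\ldots,x+a_m)$ is uniform in $V^m$, so
\[\Exp_\ba\chi(Q_\ba(x))=\chi(P(x))\Exp_{\bu\in V^m}\chi(-M(\bu))
=\chi(P(x))\Exp_{\bv\in V^m}\chi(m!\,M(\bv)),\]
where the last step rescales the first argument by $-m!\neq0$. By Fact~\ref{fact:words}, $m!\,M(\bv)=\D^m_\bv P(y)$ for all $y$. Hence the last average is
\[\Exp_{y,\bv}\chi(\D^m_\bv P(y))
=\Exp_{v_1,\ldots,v_{m-1}}\Big|\Exp_y\chi(\D_{v_{m-1}}\cdots\D_{v_1}P(y))\Big|^2,\]
which is nonnegative and therefore equals $\bias(\D^mP)$.
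\end{proof}

We also need two textbook inequalities, valid in every finite abelian group (see~\cite[Section~11.1]{TV06}). In our notation, for arbitrary functions $F,F_S\colon V\to\F$ and $m\ge d\ge1$, they read
\begin{equation}\label{eq:GCS}
\Big|\Exp_{x,\bv}\chi\Big(\sum_{S\subseteq[d]}F_S(x+v_S)\Big)\Big|
\le\prod_{S\subseteq[d]}\norm{\chi(F_S)}_{U^d}
\quad\text{and}\quad
\norm{\chi(F)}_{U^d}\le\norm{\chi(F)}_{U^m}.
\end{equation}
The first is the Gowers--Cauchy--Schwarz inequality,\footnote{The usual complex conjugations are absorbed into the signs of the $F_S$, which does not affect the norms.} and the second is the monotonicity of the Gowers norms.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Throughout, $S$ ranges over the nonempty subsets of $[d]$. For a family of polynomials $\bP=(P_S)_S$ put
\[\Lambda(\bP)=\Exp_{x,\bv}\chi\Big(f(x)+\sum_SP_S(x+v_S)\Big),\]
and let $\eta_m$ be the maximum of $|\Lambda(\bP)|$ over the families whose members have degree at most $m$. Then
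\[\eta_k\ge\bias(\D^df)\quad\text{and}\quad\cor_{<d}(f)\ge\eta_{d-1}.\]
The first inequality follows from~\eqref{eq:cube} on taking $P_S=(-1)^{|S|}f$. For the second, note that if every $P_S$ has degree below $d$, then so does $x\mapsto\sum_SP_S(x+v_S)$ for each fixed $\bv$. It therefore suffices to show that
\[\eta_{m-1}\ge\eta_m^{2^m+1}\qquad\text{for }d\le m\le k.\]

Let $\bP$ attain $\eta_m$, and put $\beta=\prod_S\bias(\D^mP_S)$. By~\eqref{eq:GCS} and $\norm{\chi(f)}_{U^d}\le1$,
\[\eta_m\le\prod_S\norm{\chi(P_S)}_{U^d}\le\prod_S\norm{\chi(P_S)}_{U^m}=\beta^{1/2^m}.\]
Now apply Lemma~\ref{lem:avg} to each factor $\chi(P_S(x+v_S))$ in $\Lambda(\bP)$, with an independent $\ba$ for each $S$. This expresses $\beta\Lambda(\bP)$ as an average of values of $\Lambda$ at families of degree at most $m-1$. Hence $\eta_{m-1}\ge\beta\eta_m\ge\eta_m^{2^m+1}$.
\end{proof}

\begin{remark}[degree $d$]
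Suppose $\deg(f)\le d<\ch(\F)$. Apply Lemma~\ref{lem:avg} with $P=f$ and $m=d$, multiply by $\chi(-f(x))$, and average over $x$. This gives $\bias(\D^df)\le\Exp_\ba\bias(f-Q_\ba)\le\cor_{<d}(f)$, which is the bound of~\cite{MR25} for $\GI_d(d)$ with exponent $1$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $\deg(f)\le d+1<\ch(\F)$. Write
\[f(x)=G(x,\ldots,x)+H(x,\ldots,x)+R(x),\]
where $G$ is a symmetric $(d+1)$-linear form, $H$ is a symmetric $d$-linear form, and $\deg(R)<d$. Define $T\colon V^{d+1}\to\F$ by
\[T(u_1,\ldots,u_{d+1})=G(u_1,\ldots,u_{d+1})+H(u_1,\ldots,u_d).\]

\subsection{Bias of the discrete derivative}

The first change of variables turns $\D^df$ into $T$. Up to normalization, this step also appears in~\cite[Proposition~5.1 and the proof of Proposition~6.4]{MM26}.

\begin{lemma}\label{lem:T}
$\bias(\D^df)=\bias(T)$.
\end{lemma}
\begin{proof}
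Apply Fact~\ref{fact:words} to each homogeneous component of $f$. No word of length below $d$ uses every $v_i$. The words of length $d$ that do so are the $d!$ orderings of $\bv$. Those of length $d+1$ are the $(d+1)!$ orderings of $(\bv,x)$ and, for each $i$, the $(d+1)!/2$ orderings of $(\bv,v_i)$. Since $G$ and $H$ are symmetric and multilinear, setting $y=x+\frac12\sum_{i=1}^dv_i$ gives
\[\D^d_\bv f(x)=(d+1)!\,G(\bv,y)+d!\,H(\bv)
=T\big(d!\,v_1,\,v_2,\ldots,v_d,\,(d+1)y\big).\]
As $\ch(\F)>d+1$, the map sending $(x,\bv)$ to this argument of $T$ is a bijection of $V^{d+1}$.
\end{proof}

\subsection{Main proof}

The second change of variables separates a tuple into its mean and its deviations from the mean.

\begin{restated}[\ref{thm:main}]
If $d\ge1$ and $\deg(f)\le d+1<\ch(\F)$, then $\cor_{<d}(f)\ge\bias(\D^df)$.
\end{restated}
\begin{proof}
Let $A=\{\ba\in V^{d+1}: a_1+\cdots+a_{d+1}=0\}$. Every $\bu\in V^{d+1}$ can be written in exactly one way as $(x+a_1,\ldots,x+a_{d+1})$ with $x\in V$ and $\ba\in A$, namely with $x=\frac1{d+1}\sum_iu_i$.

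Fix $\ba\in A$, and let $\equiv$ denote equality up to a polynomial in $x$ of degree below $d$. By multilinearity and the symmetry of $G$,
\[T(x+a_1,\ldots,x+a_{d+1})
\equiv G(x,\ldots,x)+G\Big(x,\ldots,x,\sum_{i=1}^{d+1}a_i\Big)+H(x,\ldots,x)
\equiv f(x),\]
since the middle term vanishes. So the left side equals $f(x)-P_\ba(x)$ for a polynomial $P_\ba$ of degree below $d$. By Lemma~\ref{lem:T} and the triangle inequality,
\[\bias(\D^df)=\bias(T)
=\Big|\Exp_{\ba\in A}\,\Exp_{x\in V}\chi\big(f(x)-P_\ba(x)\big)\Big|
\le\Exp_{\ba\in A}\bias(f-P_\ba)\le\cor_{<d}(f).\qedhere\]
\end{proof}

\end{document}
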